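# Weak Error of Renormalized Fluctuating Hydrodynamics for Gradient Exclusion Processes

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that a nonlinear conservative SPDE of Dean–Kawasaki type describes a lattice gas with strong local interactions beyond the Gaussian order. The particle system is any one-dimensional gradient exclusion process with positive rates and Bernoulli reversible measures, driven by a weak external field and started out of equilibrium. The SPDE is built from the two transport coefficients alone, preserves the interval $[0,1]$, and contains explicit counterterms that cannot be omitted. Its weak error is $O(N^{-1-\gamma})$ for some $\gamma>0$. The estimate persists under exponential tilts up to the large deviation scale, so exponential moments at speed $N$ are reproduced with relative error $O(N^{-\gamma})$, even if the optimal path is degenerate or not unique. In the non-degenerate case we also identify the prefactor in the hydrodynamic Laplace principle.

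**Keywords:** fluctuating hydrodynamics, exclusion process, weak error rate, renormalization, sharp large deviations.

**A.M.S. subject classification:** 60H15, 60K35, 60F10

## 1 Introduction

We study how accurately a conservative SPDE can describe particles that interact at the microscopic scale. Let $(\eta_t)_{t\in[0,T]}$ be the Markov process on $\{0,1\}^{\mathbb Z/N\mathbb Z}$ in which the occupations of $x$ and $x+1$ are exchanged at rate

$$N^2\,\tau_x\mathsf c(\eta)\,e^{(\eta_x-\eta_{x+1})E_x},\qquad E_x:=\int_{x/N}^{(x+1)/N}E(t,u)\,du. \tag{1.1}$$

Here $\tau_x$ is the shift, $E$ is a smooth field on $[0,T]\times\mathbb T$, and $\mathsf c>0$ is a local function independent of $\eta_0,\eta_1$. We assume the *gradient condition*

$$\mathsf c(\eta)(\eta_0-\eta_1)=\mathsf g-\tau_1\mathsf g \tag{1.2}$$

for some local function $\mathsf g$. Examples are simple exclusion, $\mathsf c=1$, and $\mathsf c=1+\alpha(\eta_{-1}+\eta_2)$ with $\alpha>-1/2$. The initial occupations are independent with means $\bar\rho(x/N)$, where $\bar\rho\in C^\infty(\mathbb T,(0,1))$. The empirical measure is $\pi^N_t:=N^{-1}\sum_x\eta_t(x)\delta_{x/N}$.

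Let $\Phi(r)$ be the mean of $\mathsf g$ under the Bernoulli measure of density $r$. Then $\Phi'>0$ on $[0,1]$ (Lemma 3.2), and we set

$$\chi(r):=r(1-r),\qquad \sigma:=\chi\Phi',\qquad s:=\sqrt\sigma .$$

Fluctuating hydrodynamics [Spo91, GLP99] proposes to model $\pi^N$ by

$$dm=\big[\partial^2\Phi(m)-2\partial(\sigma(m)E)\big]dt-\sqrt{2/N}\,\partial\big(s(m)\,dW\big),$$

where $\partial$ is the space derivative and $dW$ is space-time white noise. This equation is supercritical. We work with

$$dm^N=\big[\partial^2\Phi_N(m^N)-2\partial(\sigma_N(m^N)E)\big]dt-\sqrt{2/N}\,\partial\big(s_N(m^N)\,\theta\, dW\big). \tag{1.3}$$

Here $\theta$ is a smooth Fourier cutoff at frequency $K=N^\kappa$, for any fixed $\kappa\in(0,1/20]$. The renormalized coefficients and the initial datum are given in Section 1.3.

### 1.1 Main Results

A *linear statistic* is a functional $X_{\phi,G}(\mu)=\langle\mu_T,\phi\rangle+\int_0^T\langle\mu_t,G_t\rangle dt$ with smooth $\phi,G$. An *observable* is a functional $F=f\circ X$, where $X$ is a finite vector of linear statistics and $f\in C^2$.

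The main result, Theorem 4.3, provides $\gamma=\gamma(\kappa)>0$ such that for every observable

$$\big|\log\mathbf E e^{\lambda F(\pi^N)}-\log\mathbf E e^{\lambda F(m^N)}\big|\lesssim|\lambda|\,N^{-1-\gamma}\qquad\text{uniformly in }|\lambda|\le N. \tag{1.4}$$

This covers three regimes.

- As $\lambda\to0$, it gives the weak error $|\mathbf EF(\pi^N)-\mathbf EF(m^N)|\lesssim N^{-1-\gamma}$.
- For $\lambda\sim\sqrt N$, it compares the fluctuations with error $N^{-1/2-\gamma}$. No Gaussian model achieves this in general (Remark 4.7).
- For $\lambda=N$, it gives $\mathbf Ee^{NF(\pi^N)}=(1+O(N^{-\gamma}))\,\mathbf Ee^{NF(m^N)}$, with no smallness, uniqueness or non-degeneracy assumption.

Corollary 4.4 restates the last point for probabilities of rare events, and Theorem 4.5 identifies the prefactor. Proposition 4.6 shows that without the counterterms the weak error is in general of order $K/N$, which is worse than that of the deterministic hydrodynamic equation.

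The exponent $\gamma$ that we obtain is small, and we do not claim that it is sharp. The restriction to one dimension is intrinsic: for $d\ge2$, the transport coefficients do not determine a lattice gas to this accuracy (Remark 4.7).

### 1.2 Literature Review and Notations

Our starting point is [DJP25], which extends the weak error bound of [DKP24] to diffusions with smooth mean-field interactions. Rates of arbitrary order at high density are obtained in [CF23, CFIR26, DDP26]. In all these works the empirical measure solves the unregularized martingale problem exactly, so the error comes only from regularization. A lattice gas has no such exact closure.

For simple exclusion, Dirr, Fehrman and Gess [DFG20] proved that a nonlinear SPDE has the correct Gaussian limit and the correct rate function; see [FG23] for the zero-range equation. They also tested numerically, in one dimension and with a weak field, whether it is quantitatively better than its linearization. Estimate (1.4) proves this for the renormalized Itô equation, and for nonlinear $\Phi$ as well.

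Gess and Konarovskyi [GK26] obtain Gaussian approximations of simple exclusion at the rate $N^{-1/2}$ in $d=1$, and Landim and Sethuraman [LS26] prove the non-equilibrium Gaussian limit for gradient exclusion. Expansions of the SPDEs themselves appear in [GWZ26]. Hydrodynamic large deviations are known at the logarithmic level [KOV89, BFG13]. Universal corrections to them are predicted in physics [ADLW08], where cutoff-dependent coefficients are also familiar [DFBG11]. Sharp Laplace asymptotics are known for mean-field diffusions [BB90] and some subcritical singular SPDEs [FK22]. We know of no earlier such result for a general class of diffusive lattice gases.

Several ingredients of the proof are borrowed. The entropy bound adapts Yau's method [Yau91] in the sharp form of Jara and Menezes [JM18]. The block replacement follows [GJ14, GJS17], and its SPDE counterpart is a version of the Itô trick [GuJ13]. The regularity of optimal paths combines Krotov's improvement step from optimal control [Kro96] with Kruzhkov's gradient bound [Kru67].

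#### 1.2.1 Notation

Constants may depend on the model, on $T$ and on the cutoff, and $N$ is always assumed large enough. We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_*$ for the norms of $L^2(\mathbb T)$, $L^2([0,T]\times\mathbb T)$ and $L^2([0,T],H^{-1})$. Further, $e_n(u)=e^{2\pi inu}$, $\langle n\rangle=1+|n|$ and $\|X_{\phi,G}\|_{C^k}=\|\phi\|_{C^k}+\|G\|_{C^k}$.

For $j=1,2$ let $\|Z\|_{(j)}:=\inf\{a>0:\mathbf Ee^{|Z/a|^j}\le2\}$. We use $\|ZZ'\|_{(1)}\le\|Z\|_{(2)}\|Z'\|_{(2)}$ and the entropy inequality

$$\mathbf E_{\mathbf Q}|Z|\le\|Z\|_{(1)}\,(1+H(\mathbf Q|\mathbf P)). \tag{1.5}$$

The bounded Lipschitz distance between laws is $d_{BL}$.

Let $\Pi_M$ be the orthogonal projection onto the functions $\cos(\pi jt/T)e_n(u)$ with $|n|\le M$ and $0\le j\le M^{24}$. Extend functions of time evenly and $2T$-periodically. Comparison with Fejér means gives

$$\|(1-\Pi_M)(y\,e_n)\|_2^2\le\int\mathsf F_M(h)\,\|y(\cdot+h)-y\|^2_{L^2(0,T)}\,dh,\qquad|n|\le M, \tag{1.6}$$

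for a probability density $\mathsf F_M$ with $\int|h|\mathsf F_M(h)dh\lesssim M^{-12}$.

### 1.3 Formal Derivation

Fix an even $\vartheta\in C_c^\infty((-1,1),[0,1])$ that equals one near the origin. Let $\theta$ be the Fourier multiplier $\theta_n=\vartheta(n/K)$, and put $K_2=\sum_n\theta_n^2$ and $K_4=\sum_n\theta_n^4$.

Around a constant density $r$, the linearized equation has a stationary fluctuation $v$ whose $n$-th mode has variance $\chi(r)\theta_n^2/N$. Hence

$$\mathbf E\,\Phi(r+v)\approx\Phi+\frac{K_2}{2N}\chi\Phi'',\qquad \mathbf E\,\big(\theta\, s(r+v)\big)^2\approx\sigma+\frac\chi N\big(K_2ss''+K_4s'^2\big).$$

The coefficients $\Phi$ and $\sigma$ are already equilibrium averages, so these shifts have to be removed. On $[0,1]$ we therefore define

$$\Phi_N=\Phi-\frac{K_2}{2N}\chi\Phi'',\quad \sigma_N=\sigma-\frac{K_2}{2N}\chi\sigma'',\quad s_N=\Big(\sigma_N+\frac{K_2-K_4}{N}\chi s'^2\Big)^{1/2}\wedge\sqrt K\chi . \tag{1.7}$$

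Note that $\chi s'^2=\sigma'^2/(4\Phi')$ is smooth. We extend $\sigma_N$ and $s_N$ by zero, and $\Phi_N$ affinely to a $C^1$ function.

Let $\tilde\pi$ be the step function equal to $\eta_0(x)$ on $\{|u-x/N|<1/(2N)\}$. With $W$ independent of $\eta_0$, we start (1.3) from

$$m_0^N=\theta\tilde\pi\ \text{ if this function takes values in }[0,1],\qquad m_0^N=e^{K^{-2}\partial^2}\tilde\pi\ \text{ otherwise}. \tag{1.8}$$

A similar two-case preparation is used in [DDP26].

Section 2 treats well-posedness and optimal paths. Section 3 shows that, near any smooth path, the likelihood ratios of the two models reduce to the same quadratic functional. Section 4 localizes and proves (1.4). Auxiliary estimates are collected in Appendix A.

## 2 Existence, Uniqueness and Regularity

### 2.1 Global Existence and Uniqueness of (1.3)

**Lemma 2.1.** *Equation (1.3) has a unique probabilistically strong solution with continuous $L^2$ paths and $\mathbf E\int_0^T\|m_t^N\|_{H^1}^2dt<\infty$. It conserves mass and takes values in $[0,1]$.*

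**Proof.** We follow [DKP24]. We have $c\le\Phi_N'\le C$ and $\sigma_N\ge c\chi$. The square root in (1.7) is therefore selected only where $\chi\gtrsim1/K$, so $\mathrm{Lip}(s_N)\lesssim\sqrt K$. This yields

$$\sum_n\theta_n^2\|\partial((s_N(m)-s_N(\tilde m))e_n)\|_{H^{-1}}^2\lesssim K^2\|m-\tilde m\|^2,\qquad\sum_n\theta_n^2\|\partial(s_N(m)e_n)\|^2\lesssim K^2\|\partial m\|^2+K^3. \tag{2.1}$$

Since $K^2/N\to0$, the equation is weakly monotone and coercive in the triple $L^2\subset H^{-1}\subset(L^2)^*$, with Lipschitz coefficients. By [LR15, Theorem 4.2.4] it has a unique solution, which is the weak limit of the Fourier–Galerkin approximations.

The second bound in (2.1) gives a uniform $L^2$ energy estimate for these approximations. This proves the $H^1$ bound, and continuity in $L^2$ follows from Itô's formula in $H^1\subset L^2\subset H^{-1}$.

Finally, let $\Upsilon$ be convex and $C^2$, with bounded $\Upsilon''$ and zero set $[0,1]$. In Itô's formula for $\int\Upsilon(m^N)$ [Kry13], all terms containing $\sigma_N$ or $s_N$ vanish, and the remaining term is non-positive. Thus $m^N\in[0,1]$. Testing the equation against $1$ gives conservation of mass. □

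### 2.2 Regularity of Optimal Paths

Let $\mathcal K$ be the set of pairs $(\rho,\rho_T)$ of measurable $[0,1]$-valued functions on $[0,T]\times\mathbb T$ and $\mathbb T$. We denote such a pair by $\rho$. Put $\Lambda(u,p)=\log(1-\bar\rho(u)+\bar\rho(u)e^p)$ and $q_\psi=\partial\psi\,(\partial\psi+2E)$. The rate function of [KOV89] is $I=\sup_{\psi\in C^\infty}J_\psi$, where

$$J_\psi(\rho)=\langle\rho_T,\psi_T\rangle-\int_{\mathbb T}\Lambda(\cdot,\psi_0)-\int_0^T\!\!\int_{\mathbb T}\big[\rho\,\partial_t\psi+\Phi(\rho)\partial^2\psi+\sigma(\rho)q_\psi\big].$$

By density, the supremum may be taken over $\mathcal W=\{\psi\in L^2_tH^2\cap H^1_tL^2:\partial\psi\in L^\infty\}$. For $\psi\in\mathcal W$ consider

$$\partial_t\rho=\partial^2\Phi(\rho)-2\partial\big(\sigma(\rho)(E+\partial\psi)\big),\qquad\rho_0=\partial_p\Lambda(\cdot,\psi_0). \tag{2.2}$$

Smooth approximation, the maximum principle and the De Giorgi–Nash estimate [LSU68] give a solution $\rho^\psi\in\mathcal K\cap L^2_tH^1$. It has a Hölder norm bounded in terms of $\|\psi\|_\infty+\|\partial\psi\|_\infty$. It is the only distributional solution in $\mathcal K$, because the difference $\delta$ of two solutions satisfies

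$$\tfrac d{dt}\|\partial^{-1}\delta\|^2\le-c\|\delta\|^2+C\|\delta\|\|\partial^{-1}\delta\|.$$

The map $\psi\mapsto J_\psi(\rho)$ is concave, and (2.2) is its stationarity condition. Therefore

$$I(\rho)=J_\psi(\rho)\iff\rho=\rho^\psi. \tag{2.3}$$

**Proposition 2.2.** *For every observable $F=f\circ X$, the functional $F-I$ attains its maximum on $\mathcal K$. Every maximizer equals $\rho^\psi$ for a smooth solution $\psi$ of*

$$\partial_t\psi+\Phi'(\rho)\partial^2\psi+\sigma'(\rho)q_\psi=-G,\quad\psi_T=\phi,\qquad X_{\phi,G}=\nabla f(X(\rho))\cdot X. \tag{2.4}$$

*For each $k$ there is $k'$ such that $\|X_{\phi,G}\|_{C^{k'}}\le L$ implies*

$$\|\rho\|_{C^k}+\|1/\chi(\rho)\|_\infty\le C_{k,L},\qquad\|\psi\|_{C^k}\le C_{k,L}\|X_{\phi,G}\|_{C^{k'}}.$$

**Proof.** Fix $\rho\in\mathcal K$. For a continuous $[0,1]$-valued path $r$, let $a_1$, $a_2$ and $X_{\phi,G}$ be the averages of $\Phi'$, $\sigma'$ and $\nabla f(X(\cdot))\cdot X$ over the segment from $\rho$ to $r$. Lemma A.1 provides a unique $\psi\in\mathcal W$ with

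$$\partial_t\psi+a_1\partial^2\psi+a_2q_\psi=-G,\qquad\psi_T=\phi,$$

with bounds independent of $r$ and $\rho$. The map $r\mapsto\rho^\psi$ thus has relatively compact range in the uniform norm. It is continuous, by compactness and uniqueness for both equations. Schauder's theorem gives a fixed point $r=\rho^\psi$.

By the choice of the coefficients, $J_\psi(r)-J_\psi(\rho)=X_{\phi,G}(r-\rho)=F(r)-F(\rho)$. With (2.3),

$$F(r)-I(r)=F(\rho)-J_\psi(\rho)\ge F(\rho)-I(\rho).$$

So the supremum may be restricted to a compact set of continuous paths. There $I$ is lower semicontinuous, and the maximum is attained. If $\rho$ is a maximizer, equality holds above. Then $\rho=\rho^\psi=r$ by (2.3), which gives (2.4).

Now apply Lemma A.1 to (2.4) itself. It bounds $\psi$ and $\partial\psi$, and hence a Hölder norm of $\rho$, in terms of $L$. The parabolic $L^p$ estimate makes $\partial\psi$ Hölder continuous. Schauder estimates in non-divergence and divergence form [LSU68, Lie96] then give, in parabolic Hölder spaces,

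$$\rho\in C^{j+\alpha}\ \Rightarrow\ \psi\in C^{j+2+\alpha}\ \Rightarrow\ \rho\in C^{j+1+\alpha},\qquad j\ge0.$$

Since $\sigma\lesssim\chi$, the maximum principle in (2.2) bounds $\chi(\rho)$ from below. The last estimate follows by reading (2.4) as a linear equation with drift $\sigma'(\rho)(\partial\psi+2E)$. □

## 3 Itô's Formula and Tilted Dynamics

### 3.1 Change of Measure

Fix a sufficiently large integer $k_0=k_0(\kappa)$ and write $|\psi|=\|\psi\|_{C^{k_0}}$. Call a smooth $\psi$ *$B$-regular* if $\rho=\rho^\psi$ satisfies $|\psi|+\|\rho\|_{C^{k_0}}+\|1/\chi(\rho)\|_\infty\le B$. Throughout this section $\psi$ is $B$-regular, and constants may depend on $B$. Coefficients written without an argument are evaluated at $\rho$. We put

$$U=E+\partial\psi,\qquad w=\tfrac12\big(\Phi''\partial^2\psi+\sigma''q_\psi\big).$$

Let $\mu^N$ denote either $\pi^N$ or $m^N$, and define

$$NJ^N_\psi=N\langle\mu_T^N,\psi_T\rangle+N\langle\pi_0^N-\mu^N_0,\psi_0\rangle-\sum_x\Lambda\big(\tfrac xN,\psi_0(\tfrac xN)\big)-\int_0^T\big(N\langle\mu_t^N,\partial_t\psi\rangle+\mathcal C_t\big)dt.$$

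For the particles, $\mathcal C_t=\mathcal H[U]-\mathcal H[E]$, where $\mathcal H[U]=N^2\sum_x\tau_x\mathsf c\,(e^{(\eta_x-\eta_{x+1})U_x}-1)$. For the SPDE,

$$\mathcal C_t=N\big(\langle\Phi_N(m),\partial^2\psi\rangle+2\langle\sigma_N(m),E\partial\psi\rangle+\|\theta(s_N(m)\partial\psi)\|^2\big).$$

By Girsanov's theorem, $d\mathbf P^\psi=e^{NJ_\psi^N}d\mathbf P$ is a probability measure. Let $\nu_t$ be the product measure with means $\rho_t(x/N)$. Under $\mathbf P^\psi$ we have $\eta_0\sim\nu_0$. The particles move with field $U$, while the SPDE gains the drift $-2\partial\big(s_N(m)\theta^2(s_N(m)\partial\psi)\big)$.

Write $\bar\eta_x=\eta_x-\rho_t(x/N)$. The fluctuation fields of the two models are

$$Y_t=N^{-1/2}\sum_x\bar\eta_x\delta_{x/N},\qquad\text{respectively}\qquad Y_t=\sqrt N(m^N_t-\rho_t).$$

Let $(\phi,G)$ be given by the first two identities in (2.4), and define the remainder $R$ by

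$$NJ_\psi^N=NI(\rho)+\sqrt N\,X_{\phi,G}(Y)-R. \tag{3.1}$$

We approximate $R$ by a square of $Y$ with the diagonal removed:

$$\mathcal Q_\epsilon(w,Y)=\int_0^T\langle w_tY_t,\varsigma_\epsilon*Y_t\rangle\,dt,\qquad\varsigma_\epsilon=\epsilon^{-1}\varsigma(\cdot/\epsilon),\quad\varsigma(u)=\tfrac12\big(1-\big||u|-1\big|\big)_+ .$$

Since $|\hat\varsigma(\xi)|\lesssim\langle\xi\rangle^{-2}$, this quadratic form has norm $\lesssim\epsilon^{-2}|\psi|$ with respect to $\|\cdot\|_*$.

Let $\mathcal AY=\partial^2(\Phi'Y)-2\partial(\sigma'UY)$. Let $\mathcal Y$ be the Gaussian solution of

$$d\mathcal Y=\mathcal A\mathcal Y\,dt-\partial(\sqrt{2\sigma}\,dW),$$

started from an independent white noise of variance $\chi(\rho_0)$.

Finally, put $[Z]_j=\|1_{\Omega_N}Z\|_{(j)}$ under $\mathbf P^\psi$. For the particles $\Omega_N$ is the whole space, and for the SPDE it is the event in Lemma 3.5.

**Proposition 3.1.** *The following hold for both models, with some $\epsilon_0>0$.*

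*(i) $[X(Y)]_2\lesssim\|X\|_{C^2}$ for linear statistics, $[\|Y\|_*^2]_1\lesssim1$, and $[\|(1-\Pi_M)Y\|_*^2]_1\lesssim1/M$ for $1\le M\le K^{1/6}$.*

*(ii) If $\epsilon\in[K^{-1/3},\epsilon_0]$ and $\epsilon N\in\mathbb N$, then $R=\mathcal Q_\epsilon(w,Y)+|\psi|(R_1+R_2)$, where*

$$[R_1]_1\lesssim\sqrt\epsilon,\qquad|R_2|\lesssim\epsilon^{-2}\|Y\|_*^2,\qquad\mathbf E^\psi|R_2|\lesssim K^{-1}.$$

*(iii) If $X=(X_1,\dots,X_d)$ and $\|X_i\|_{C^{k_0}}\le d$, then $d_{BL}(X(Y),X(\mathcal Y))\lesssim d^{C_0}K^{-1/3}$, with an absolute constant $C_0$.*

For each model we prove (ii) and the three properties below. Parts (i) and (iii) are deduced from them in Section 3.4.

**(M1)** $[\langle Y_t,\phi\rangle]_2\lesssim\|\phi\|_{C^2}$, and $\big[\sum_n(M+|n|)^{-2}|\hat Y_t(n)|^2\big]_1\lesssim1/M$ for $1\le M\le K$.

**(M2)** $[\hat Y_t(n)-\hat Y_{t'}(n)]_2\lesssim\langle n\rangle^4(|t-t'|^{1/2}+K^{-1})$.

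**(M3)** Take any $X_{\phi,G}$ with $\|X_{\phi,G}\|_{C^{k_0}}\le1$, and solve $\partial_t\varphi+\mathcal A^*\varphi=-G$, $\varphi_T=\phi$. Then

$$X_{\phi,G}(Y)=N^{-1/2}\sum_x\varphi_0(x/N)\,\bar\eta_x|_{t=0}+\mathcal M^\varphi_T+\mathrm{Err},\qquad[\mathrm{Err}]_1\lesssim K^{-1}.$$

Here $\mathcal M^\varphi$ is a martingale with jumps $O(N^{-3/2})$. For two such functions, $\frac d{dt}\langle\mathcal M^\varphi,\mathcal M^{\tilde\varphi}\rangle_t$ is within $O(K^{-1})$ of $2\langle\sigma\partial\varphi_t,\partial\tilde\varphi_t\rangle$ in $L^1(\mathbf P^\psi)$.

### 3.2 Entropy Bound for the Particle System

Put $\mathsf a=\frac12\mathsf c\,(\eta_0-\eta_1)^2$. By (1.2) and summation by parts,

$$\mathcal H[U]=\sum_x\big[N^2(\sinh U_x-\sinh U_{x-1})\,\tau_x\mathsf g+2N^2(\cosh U_x-1)\,\tau_x\mathsf a\big]. \tag{3.2}$$

Up to $O(N^{-2})$, the two coefficients are $\partial U(x/N)$ and $U((x+\frac12)/N)^2$. In the difference $\mathcal H[U]-\mathcal H[E]$, these errors are $O(|\psi|N^{-2})$.

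**Lemma 3.2.** *$\Phi'(r)$ is the Bernoulli mean of $\mathsf c$. Moreover,*

$$\nu_t(\tau_x\mathsf g)=\Phi\big(\rho_t(\tfrac xN)\big)+O(N^{-2}),\qquad\nu_t(\tau_x\mathsf a)=\sigma\big(\rho_t(\tfrac{x+1/2}N)\big)+O(N^{-2}).$$

**Proof.** For any smooth profile $\rho$, product means of local functions are polynomials in the values of $\rho$. Taylor expansion gives

- $\Phi(\rho)+N^{-1}b_1(\rho)\partial\rho+\dots$ for $\tau_x\mathsf g$, evaluated at $x/N$;
- $\tilde{\mathsf c}(\rho)+N^{-1}b_2(\rho)\partial\rho+\dots$ for $\tau_x\mathsf c$, evaluated at $(x+\frac12)/N$.

Take means in (1.2) and expand around the midpoint. The first two orders read $\tilde{\mathsf c}(\rho)\partial\rho=\partial\Phi(\rho)$ and $b_2(\rho)(\partial\rho)^2=\partial(b_1(\rho)\partial\rho)$. As the profile is arbitrary, $\tilde{\mathsf c}=\Phi'$ and $b_1=b_2=0$. Lastly, $\frac12(\eta_x-\eta_{x+1})^2$ is independent of $\tau_x\mathsf c$, and its mean is $\chi(\rho)+O(N^{-2})$ at the midpoint. □

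Fix $t$ and write $\nu=\nu_t$. For a density $f$ with respect to $\nu$, let

$$H(f)=\nu(f\log f),\qquad\mathcal D(f)=N^2\sum_x\nu\big((\sqrt{f(\eta^{x,x+1})}-\sqrt{f(\eta)})^2\big).$$

Let $h$ be a local function with Bernoulli mean $\tilde h(r)$, which is a polynomial. With $\bar\eta^\ell_x=\ell^{-1}\sum_{y=1}^\ell\bar\eta_{x+y}$, set

$$S(h,\zeta)=\sum_x\zeta(\tfrac xN)\big[\tau_xh-\nu(\tau_xh)-\tilde h'(\rho(\tfrac xN))\bar\eta_x\big],$$

$$S_\ell(h,\zeta)=\sum_{k\ge2}\frac1{k!}\sum_x\big(\zeta\,\tilde h^{(k)}(\rho)\big)(\tfrac xN)\prod_{j=0}^{k-1}\bar\eta^\ell_{x+j\ell}.$$

**Lemma 3.3.** *For $h\in\{\mathsf g,\mathsf a\}$, $\|\zeta\|_\infty\le1$ and $1\le\ell\le\epsilon_0N$,*

$$|\nu(f\,(S-S_\ell))|\lesssim\sqrt{\ell/N}\,\big(1+H(f)+\mathcal D(f)\big).$$

**Proof.** Expand $\tau_xh-\nu(\tau_xh)$ in the monomials $\prod_{y\in A}\bar\eta_{x+y}$, $A\ne\emptyset$. The coefficients are $h_A(\rho(x/N))+O(1/N)$, with $\sum_{|A|=k}h_A=\tilde h^{(k)}/k!$. By Lemma A.2(a) and (1.5), the $O(1/N)$ terms contribute $O(N^{-1/2}(1+H))$. It remains to turn each sum $\sum_xw_x\prod_{y\in A}\bar\eta_{x+y}$, with $|A|=k\ge2$ and $|w_x|\lesssim1$, into a product of $k$ adjacent block averages.

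*One move at scale $l$.* Replace one factor, the average of $\bar\eta$ over an interval $x+A_1$, by the average over an interval $x+A_2$. Assume that the other factors are averages over mutually disjoint intervals of length at least $l$, which avoid the convex hull of $(x+A_1)\cup(x+A_2)$. Assume also that all sites lie within $O(l)$ of $x$. The product $\xi_x$ of the other factors is then centred, and $\|\xi_x\|_{(2)}\lesssim l^{-1/2}$.

Summing by parts, the move changes the sum by

$$\sum_z(\bar\eta_z-\bar\eta_{z+1})\Theta_z,\qquad\Theta_z=\sum_xw_x\,\iota(z-x)\,\xi_x,$$

where $|\iota|\le1$ is supported on the bonds of the hull of $A_1\cup A_2$. In particular $\Theta_z$ does not depend on $\eta_z,\eta_{z+1}$. By (1.5), $\nu(f\Theta_z^2)\lesssim l(1+H)$.

Let $\omega_z=\nu(\bar\eta_z-\bar\eta_{z+1}\,|\,\eta_z+\eta_{z+1})$, which is centred and $O(1/N)$. The function $\bar\eta_z-\bar\eta_{z+1}-\omega_z$ has mean zero on each pair $\{\eta,\eta^{z,z+1}\}$. By Cauchy–Schwarz,

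$$\sum_z\big|\nu\big(f(\bar\eta_z-\bar\eta_{z+1}-\omega_z)\Theta_z\big)\big|\lesssim\sum_z\nu\big(|\Theta_z|\,|f(\eta^{z,z+1})-f|\big)\lesssim N^{-1}\mathcal D^{1/2}\big(Nl(1+H)\big)^{1/2}.$$

The rest is $\sum_xw_x\xi_x\sum_y\iota(y)\omega_{x+y}$. The inner sum is independent of $\xi_x$ and has $(2)$-norm $O(\sqrt l/N)$. Each summand in $x$ is thus centred with $(1)$-norm $O(1/N)$. Lemma A.2(a) bounds the $(1)$-norm of the total by $C\sqrt{l/N}$. Hence one move costs $C\sqrt{l/N}(1+H+\mathcal D)$.

*Iteration.* Boundedly many moves at scale one turn $A$ into $\{1,\dots,k\}$. For $l<l'\le2l$, we pass from the blocks $(jl,(j+1)l]$ to the blocks $(jl',(j+1)l']$ by $k$ moves, starting with the rightmost block. Doubling until $\ell$ is reached gives a geometric series. □

The next bound holds simultaneously for all changes of measure, which turns it into an exponential estimate.

**Lemma 3.4.** *Let $\log(d\mathbf Q/d\mathbf P^\psi)$ be bounded, and let $f_t\nu_t$ be the law of $\eta_t$ under $\mathbf Q$. Then*

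$$\sup_{t\le T}H(f_t)+\int_0^T\mathcal D(f_t)\,dt\lesssim1+H(\mathbf Q|\mathbf P^\psi).$$

*Consequently, under $\mathbf P^\psi$, for every function $Z$ of the configuration and $j=1,2$,*

$$\|Z(\eta_t)\|_{(j)}\lesssim\|Z\|_{(j),\nu_t},\qquad\Big\|\int_0^T(S-S_\ell)(h,\zeta_t)\,dt\Big\|_{(1)}\lesssim\sqrt{\ell/N}\,\|\zeta\|_\infty. \tag{3.3}$$

**Proof.** Let $r_x$ be the rates and $L_t$ the generator under $\mathbf P^\psi$. Under $\mathbf Q$ the jumps have predictable intensities $\alpha_xr_x$, and

$$H(\mathbf Q|\mathbf P^\psi)=H(f_0)+\int_0^Tj_t\,dt,\qquad j_t=\mathbf E_{\mathbf Q}\sum_xr_x(\alpha_x\log\alpha_x-\alpha_x+1).$$

With $f^x=f_t(\eta^{x,x+1})$ and $f=f_t(\eta)$, the forward equation gives

$$\tfrac d{dt}H(f_t)=\mathbf E_{\mathbf Q}\sum_x\alpha_xr_x\log(f^x/f)-\nu_t(f_t\,\partial_t\log\nu_t).$$

Apply $\alpha y\le(\alpha\log\alpha-\alpha+1)+e^y-1$ with $y=\frac12\log(f^x/f)$. Then use $2(\sqrt{ff^x}-f)=f^x-f-(\sqrt{f^x}-\sqrt f)^2$. We obtain

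$$\tfrac d{dt}H(f_t)\le2j_t-c\,\mathcal D(f_t)+\nu_t(f_t\mathcal V_t),\qquad\mathcal V_t=L_t^*1-\partial_t\log\nu_t,$$

where the adjoint is taken in $L^2(\nu_t)$.

With $p=\log(\rho/(1-\rho))$, we have $\mathcal V_t=\mathcal H[\partial p-U]-\mathcal H[U]-\sum_x\partial_tp(x/N)\bar\eta_x$ and $\nu_t(\mathcal V_t)=0$. Equation (2.2) reads

$$\partial_tp=\Phi'\,(\partial^2p-2\partial U)+\sigma'\,\partial p\,(\partial p-2U).$$

So the linear terms cancel, and (3.2) gives

$$\mathcal V_t=S(\mathsf g,\partial^2p-2\partial U)+S(\mathsf a,\partial p(\partial p-2U))+O(1).$$

Apply Lemma 3.3 with $\ell/N$ a small constant. Since $|S_\ell|\lesssim\sum_x(\bar\eta_x^\ell)^2$ has $(1)$-norm $O(N/\ell)$, we get $\nu_t(f_t\mathcal V_t)\le\frac c2\mathcal D(f_t)+C(1+H(f_t))$. Grönwall's lemma proves the first claim.

Suppose that a bounded variable $Z$ satisfies $|\mathbf E_{\mathbf Q}Z|\le a(1+H(\mathbf Q|\mathbf P^\psi))$ for all such $\mathbf Q$. The choice $d\mathbf Q\propto e^{\pm Z/a}d\mathbf P^\psi$ gives $\log\mathbf E^\psi e^{\pm Z/a}\le1$, so $\|Z\|_{(1)}\lesssim a$. Together with (1.5) and Lemma 3.3, this yields (3.3). For $j=2$, apply the case $j=1$ to $Z^2$. □

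**Proof of (M1)–(M3) for the particles.** Lemma A.2(a) and (3.3) give $[\langle Y_t,\phi\rangle]_2\lesssim\|\phi\|_\infty$, and hence (M1).

Differentiating (3.2) in the direction $\partial\varphi$ and using (2.2), we find

$$d\langle Y,\varphi\rangle=\langle Y,(\partial_t+\mathcal A^*)\varphi\rangle dt+N^{-1/2}\big[S(\mathsf g,\partial^2\varphi)+S(\mathsf a,2U\partial\varphi)+O(\|\varphi\|_{C^3})\big]dt+d\mathcal M^\varphi .$$

By (3.3) with $\ell=\lfloor\epsilon_0N\rfloor$, the time integral of the square bracket has $(1)$-norm $O(\|\varphi\|_{C^3})$. The covariation rate of the martingales is $2N^{-1}\sum_x(\partial\varphi\,\partial\tilde\varphi)(x/N)\tau_x\mathsf a+O(1/N)$. By (3.3) it is within $O(N^{-1/2})$ of $2\langle\sigma\partial\varphi,\partial\tilde\varphi\rangle$ in $L^1$. This proves (M3).

For (M2), take $\varphi=e_n$. By (3.3), the drift has $(2)$-norm $O(\langle n\rangle^3)$ at each time. The martingale increment has jumps $O(|n|N^{-3/2})$ and predictable variation $O(n^2|t-t'|)$, and it is surely $O(\langle n\rangle^3\sqrt N)$. Bernstein's martingale inequality therefore bounds its squared $(2)$-norm by $C(n^2|t-t'|+\langle n\rangle^4/N)$. □

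**Proof of (ii) for the particles.** Riemann sums of smooth periodic functions have error $O(N^{-2})$. By (3.2) and Lemma 3.2,

$$R=\int_0^T\big[S(\mathsf g,\partial^2\psi)+S(\mathsf a,q_\psi)\big]dt+|\psi|R_0 .$$

Here $R_0$ consists of an $O(1/N)$ term and of centred local terms with coefficients $O(1/N)$, which come from the midpoint shift. Thus $[R_0]_1\lesssim N^{-1/2}$. Use (3.3) to replace $S$ by $S_\ell$ with $\ell=\epsilon N$.

Let $|\psi|R_2$ collect the terms with $k\ge3$. Then $|R_2|\lesssim\int\sum_x|\bar\eta_x^\ell|^3dt$, which has mean $O(N\ell^{-3/2})=O(K^{-1})$. Also $|\bar\eta^\ell_x|\le1$, and

$$\sum_x(\bar\eta_x^\ell)^2=\|Y_t*\epsilon^{-1}1_{[-\epsilon,0]}\|^2\lesssim\epsilon^{-2}\|Y_t\|_{H^{-1}}^2. \tag{3.4}$$

The terms with $k=2$ add up to $\sum_xw(x/N)\bar\eta^\ell_x\bar\eta^\ell_{x+\ell}$. A pair of sites at distance $j$ occurs in this sum for $(\ell-|j-\ell|)_+$ values of $x$. The sum therefore differs from $\langle wY,\varsigma_\epsilon*Y\rangle$ by a quadratic form in $\bar\eta$ with zero diagonal and $O(N\ell)$ entries of size $O(|\psi|/N)$. By Lemma A.2(b) and (3.3), this form has $(1)$-norm $O(|\psi|\sqrt\epsilon)$. □

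### 3.3 Itô's Formula for the SPDE

Write $m=m^N$, $v=s_N(m)-s(\rho)$ and $b=s'(\rho)\partial\psi$. From now on $W$ is the Wiener process under $\mathbf P^\psi$.

The coefficients (1.7) are bounded and $\rho$ stays away from $0$ and $1$. Their Taylor expansions around $\rho$ therefore have uniform remainders for all $m\in[0,1]$. In particular $\sqrt N|v|\lesssim1+|Y|$. By the choice of $k_0$, $\|(1-\theta^2)(s\partial\psi)\|_\infty\lesssim|\psi|N^{-2}$. Expanding to first order gives

$$dY=[\mathcal A_KY+\partial^2\mathfrak r_1+\partial\mathfrak r_2]\,dt-\sqrt2\,\partial(s_N(m)\theta\,dW), \tag{3.5}$$

$$\mathcal A_KY=\mathcal AY+2\partial\big(s(1-\theta^2)(bY)\big),\qquad\|\mathfrak r_1\|+\|\mathfrak r_2\|\lesssim N^{-1/2}(K+\|Y\|_{H^1}^2).$$

Put $y=\sqrt N(\tilde\pi-\mathbf E^\psi\tilde\pi)$, $\mathcal N_0=\|e^{K^{-2}\partial^2}y\|^2$ and

$$\mathcal N=1+\mathcal N_0+\sup_{t\le T}\|Y_t\|^2+\int_0^T\|Y_t\|^2_{H^1}dt.$$

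**Lemma 3.5.** *We have $\mathbf E^\psi e^{c\mathcal N}\le e^{CK^3}$, so $\Omega_N:=\{\mathcal N\le K^4\}$ satisfies $\mathbf P^\psi(\Omega_N^c)\le e^{-cK^4}$. Moreover, for every $M\ge1$,*

$$|R|\lesssim|\psi|\big(\|Y\|_2^2+K+\mathcal N/K\big),\qquad\|(1-\Pi_M)Y\|_2^2\lesssim M^{-2}(\mathcal N+\mathcal N_M), \tag{3.6}$$

*where $\|\mathcal N_M\|_{(1)}\lesssim1$.*

**Proof.** As a quadratic form in $\bar\eta$, $\mathcal N_0$ is non-negative with operator norm $O(1)$ and trace $O(K)$. Lemma A.2(b) gives $\mathbf E^\psi e^{c\mathcal N_0}\le e^{CK}$.

In the second case of (1.8) we have $N\lesssim\|\theta y\|_\infty^2\lesssim K\mathcal N_0$. That case is thus excluded on $\Omega_N$. The heat kernel in (1.8) changes smooth functions by $O(K^{-2})$, so in both cases

$$\|Y_0\|^2\lesssim1+\mathcal N_0,\qquad N|\langle m_0-\pi_0^N,\psi_0\rangle|\lesssim|\psi|\big(N^{-1}+1_{\Omega_N^c}\mathcal N/K\big). \tag{3.7}$$

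The drift of $Y$ can also be written as $\partial(\Phi_N'(m)\partial Y+\mathfrak r)$ with $\|\mathfrak r\|\lesssim1+\|Y\|$. With (2.1), Itô's formula gives

$$d\|Y\|^2\le\big(-c\|\partial Y\|^2+C\|Y\|^2+CK^3\big)dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\lesssim\|\partial Y\|^2dt.$$

By the exponential martingale inequality, $\mathcal M^*=\sup_t(\mathcal M_t-\frac c2\int_0^t\|\partial Y\|^2)$ has bounded $(1)$-norm. Grönwall's lemma yields $\mathcal N\lesssim K^3+\mathcal N_0+\mathcal M^*$, which proves the first claim.

The bound on $R$ follows from (3.7) and first-order Taylor expansion of $\mathcal C_t$.

In the last bound, the modes $|n|>M$ contribute $O(M^{-2}\mathcal N)$. For $|n|\le M$, the process $\hat Y(n)$ has drift $O(M^2\mathcal N^{1/2})$ and a martingale part with variation rate $O(M^2)$. Apply (1.6) to the two parts separately. □

**Proof of (M1)–(M3) for the SPDE.** As $\kappa\le1/20$, on $\Omega_N$ we have

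$$\int_0^T(\|\mathfrak r_1\|+\|\mathfrak r_2\|)\,dt\lesssim K^4N^{-1/2}\le K^{-6}. \tag{3.8}$$

Solve the backward equation $(\partial_t+\mathcal A_K^*)\varphi=0$ on $[0,t]$ with terminal value $\phi$. Since $\theta$ is a contraction on all Sobolev spaces, the energy estimates are uniform in $K$:

$$\sup\|\varphi\|^2+\int\|\partial\varphi\|^2\lesssim\|\phi\|^2,\qquad\sup\|\varphi\|_{H^2}\lesssim\|\phi\|_{H^2}.$$

Test (3.5) against $\varphi$. On $\Omega_N$ we have $\|Y_0-\theta y\|\lesssim N^{-1/2}$, so the initial term is sub-Gaussian by Hoeffding's inequality. The martingale has variation $O(\|\phi\|^2)$. Hence

$$[\langle Y_t,\phi\rangle]_2\lesssim\|\phi\|+K^{-6}\|\phi\|_{H^2}. \tag{3.9}$$

This bounds the modes $|n|\le K^3$ uniformly. The other modes contribute at most $K^{-6}\mathcal N\le K^{-2}$ to the sum in (M1), which proves (M1).

For (M2), test (3.5) against $e_n$, and use (3.8) and (3.9) with $\phi=\mathcal A_K^*e_n$.

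For (M3), test against the function $\varphi$ given there. We have $\|(\mathcal A_K^*-\mathcal A^*)\varphi\|\lesssim K^{-3}$, and $\|Y\|\le K^2$ on $\Omega_N$. With (3.8) and $\|(1-\theta)\varphi_0\|\lesssim1/N$, this bounds Err. The covariation rate is $2\langle\theta(s_N(m)\partial\varphi),\theta(s_N(m)\partial\tilde\varphi)\rangle$, which has the required value up to $O(\|v\|+K^{-1})$. □

The next lemma identifies the divergent part of $Y^2$ up to an error $o(1)$.

**Lemma 3.6.** *Let $(\omega,K_\omega)$ be $(1,K_2)$ or $(\theta^2,K_4)$. Let $\zeta$ be bounded in $C^{k_0-2}$ and $K^{-1/3}\le\epsilon\le\epsilon_0$. Then*

$$\Big[\int_0^T\big(\langle\zeta Y,\omega Y\rangle-K_\omega\langle\zeta,\chi\rangle\big)dt-\mathcal Q_\epsilon(\zeta,Y)\Big]_1\lesssim\sqrt\epsilon.$$

**Proof.** We use the notation $\Gamma$ and $\simeq$ of Section A.3. By (M1), $[\|\Gamma^{-1}Y_t\|^2]_1\lesssim\epsilon$. Define the symbols

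$$\mathsf p(\xi)=\omega(\xi)-\hat\varsigma(\epsilon\xi),\qquad\mathsf k(\xi)=\mathsf p(\xi)/(2\pi\xi)^2.$$

They have orders $0$ and $-2$. Indeed, $\hat\varsigma$ and its derivatives are $O(\langle\xi\rangle^{-2})$, both $1-\hat\varsigma$ and $1-\vartheta^2$ vanish to second order at $0$, and $\epsilon^{-1}\le K$.

Put $\alpha=\zeta/(2\Phi')$ and $\mathcal B=\alpha\mathsf k+\mathsf k\alpha$. We apply Itô's formula to $\frac12\langle Y,\mathcal BY\rangle$. The boundary terms and the term with $\partial_t\alpha$ are $O(\|\Gamma^{-1}Y\|^2)$.

*Drift.* By Lemma A.3(a), we may drop the first-order part of $\mathcal A_K$ and commute $\partial^2$ with $\alpha$. By Lemma A.3(b),

$$\mathcal B\mathcal A_K\simeq-\alpha\,\mathsf p\,\Phi'-\mathsf p\,\alpha\,\Phi'\simeq-\zeta\,\mathsf p.$$

This produces $-\langle\zeta Y,\omega Y\rangle+\langle\zeta Y,\varsigma_\epsilon*Y\rangle$. The remainders contribute $O(\int\|Y\|(\|\mathfrak r_1\|+\|\mathfrak r_2\|)dt)$, which is $O(K^{-4})$ on $\Omega_N$.

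*Martingale.* Its variation satisfies $\langle\mathcal M\rangle_T\lesssim\int\|\Gamma^{-1}Y\|^2dt$. By Cauchy–Schwarz,

$$\mathbf E^\psi[1_{\Omega_N}e^{\pm a\mathcal M_T}]\le\mathbf E^\psi[1_{\Omega_N}e^{2a^2\langle\mathcal M\rangle_T}]^{1/2}.$$

Taking $a=c\epsilon^{-1/2}$ gives $[\mathcal M_T]_1\lesssim\sqrt\epsilon$.

*Itô correction.* Let $\delta_K=\sum_n\theta_n^2e_n$. It is even, and $|\delta_K(u)|\lesssim K(1+K|u|)^{-4}$. Identifying multipliers with their convolution kernels, the correction equals

$$2\iint s_N(m(u))\,s_N(m(u'))\,\delta_K(u-u')\,\big[\alpha(u)(\omega-\varsigma_\epsilon)(u-u')-\partial\alpha(u)\,\partial\mathsf k(u-u')\big]du\,du'.$$

We treat its three terms separately.

- Since $\varsigma_\epsilon(u)\le\epsilon^{-2}|u|$, the term with $\varsigma_\epsilon$ is $O(\epsilon^{-2}K^{-1})=O(\epsilon)$.
- The kernel $\partial\mathsf k$ is odd. It is bounded, because $\partial^2\mathsf k=-\mathsf p$ is a measure of bounded total variation. Symmetrizing in $(u,u')$ gains a factor $|u-u'|$, so this term is $O(K^{-1})$.
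- In the term with $\omega$, replacing $s_N(m)$ by $s(\rho)$ costs $O(K\|v\|)$, which is $O(K^{-1})$ on $\Omega_N$. The measure $\delta_K\omega$ is even and non-negative, with mass $K_\omega$ and second moment $O(K^{-1})$. This term is therefore $2K_\omega\langle\alpha,\sigma\rangle+O(K^{-1})$.

Since $2\alpha\sigma=\zeta\chi$, the claim follows. □

**Proof of (ii) for the SPDE.** On compact subsets of $(0,1)$, (1.7) gives

$$s_N=s-\frac{\chi}{2Ns}(K_2ss''+K_4s'^2)+O(K^2/N^2).$$

We also have

$$\|\theta(s_N(m)\partial\psi)\|^2=\|s\partial\psi\|^2+2\langle v,s(\partial\psi)^2\rangle+\|\theta(v\partial\psi)\|^2+O(|\psi|N^{-2}).$$

Expand $\Phi_N(m)$, $\sigma_N(m)$ and $v$ to second order. Note that $w-b^2=\frac12\Phi''\partial^2\psi+\sigma''E\partial\psi+ss''(\partial\psi)^2$. The error in $\mathcal C_t$ is $O\big(|\psi|N^{-1/2}(1+\|Y\|)(K+\|Y\|_{H^1}^2)\big)$. With (3.7), we obtain on $\Omega_N$

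$$R=\int_0^T\big[\langle w-b^2,Y^2-K_2\chi\rangle+\|\theta(bY)\|^2-K_4\langle b^2,\chi\rangle\big]dt+O(|\psi|K^{-4}). \tag{3.10}$$

By Lemma A.3(b), $b\theta^2b\simeq b^2\theta^2$. Apply Lemma 3.6 to $\zeta=(w-b^2)/|\psi|$ with $\omega=1$, and to $\zeta=b^2/|\psi|$ with $\omega=\theta^2$. This proves (ii) with $R_2=0$. □

### 3.4 Proof of Proposition 3.1

It remains to prove (i) and (iii).

The first two bounds in (i) follow from (M1), and so does the contribution of the modes $|n|>M$ to the third. By (1.6) and (M2), the modes $|n|\le M$ contribute $O(M^9(M^{-12}+K^{-2}))=O(M^{-3})$.

For (iii), let $\varphi=(\varphi^i)$ correspond to $X$ as in (M3), and take $\Upsilon\in C_b^3(\mathbb R^d)$. Let $\Upsilon_t$ be its convolution with the centred Gaussian law of covariance $\int_t^T2\langle\sigma\partial\varphi^i,\partial\varphi^j\rangle$. Let $\xi$ be the initial sum in (M3).

Apply Itô's formula to $\Upsilon_t(\xi+\mathcal M^\varphi_t)$, expanding the jumps to second order. By (M3),

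$$|\mathbf E^\psi\Upsilon(\xi+\mathcal M_T^\varphi)-\mathbf E^\psi\Upsilon_0(\xi)|\lesssim d^{C_0}K^{-1}\|\Upsilon\|_{C^3}.$$

Lindeberg's method replaces the independent summands of $\xi$ by Gaussians, with error $d^{C_0}N^{-1/2}\|\Upsilon\|_{C^3}$. The resulting covariance is that of $X(\mathcal Y)$, up to a Riemann sum error. The term Err and the event $\Omega_N^c$ are within the same bound. Mollifying a bounded Lipschitz function at scale $K^{-1/3}$ gives (iii). □

## 4 Weak-Error Estimation

Linear statistics of $\mu^N$ are uniformly bounded, so we may assume $f\in C^2_b$.

### 4.1 Laplace Upper Bound

**Lemma 4.1.** *For both models,*

$$\limsup_{N\to\infty}N^{-1}\log\mathbf Ee^{NF(\mu^N)}\le\max_{\mathcal K}(F-I).$$

*For fixed $X$, this holds uniformly over $f$ in bounded subsets of $C^2_b$.*

**Proof.** Uniformity follows from the Arzelà–Ascoli theorem, so fix $f$. Let $d\mathbf Q_N\propto e^{NF}d\mathbf P$. Then $H(\mathbf Q_N|\mathbf P)\lesssim N$. For smooth $\zeta_1,\dots,\zeta_k$ we have $\mathbf E\exp(N\max_iJ^N_{\zeta_i})\le k$. The variational formula for the entropy gives

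$$N^{-1}\log\mathbf Ee^{NF}=\mathbf E_{\mathbf Q_N}F-N^{-1}H(\mathbf Q_N|\mathbf P)\le\mathbf E_{\mathbf Q_N}\big[F-\max_iJ^N_{\zeta_i}\big]+N^{-1}\log k. \tag{4.1}$$

Apply Section 3 with $\psi=0$. By (1.5), Proposition 3.1(i) and (3.6), the laws of $\mu^N$ under $\mathbf Q_N$ are tight. This holds in the norm $\|\cdot\|_*$ for the particles and in $\|\cdot\|_2$ for the SPDE. The values $\mu_T^N$ stay in a compact subset of $H^{-1}$. Pass to a subsequence that realizes the limsup and converges in law to a random $\rho\in\mathcal K$.

The variables $J^N_{\zeta_i}$ are uniformly bounded. We claim that they converge jointly with $\mu^N$ to $J_{\zeta_i}(\rho)$.

For the SPDE, this follows from strong $L^2$ convergence and uniform convergence of the coefficients.

For the particles, (3.3) and (1.5) allow us to replace $S/N$ by $S_\ell/N$, with $\ell=\lfloor\epsilon N\rfloor$, at a cost $O(\sqrt\epsilon)$ in $L^1(\mathbf Q_N)$. By (3.4), the bounded block averages converge in $L^2$ to the averages of $\rho-\rho^0$ over intervals of length $\epsilon$. As $\epsilon\to0$, the terms add up to the Taylor expansions of the polynomials $\Phi(\rho)$ and $\sigma(\rho)$ around $\rho^0$. This proves the claim.

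The right side of (4.1) thus converges to $\mathbf E[F(\rho)-\max_iJ_{\zeta_i}(\rho)]$. Let the $\zeta_i$ exhaust a countable dense family and use monotone convergence. □

### 4.2 Comparison near an Optimal Path

For $M\ge1$, let $\Xi$ be the $\mathbb R^d$-valued linear statistic consisting of $X$ and of the coordinates of $\Pi_M\mu$ in a real $L^2$-orthonormal basis. For $\beta\in(0,1]$, $A\ge0$ and $z\in\mathbb R^d$, put

$$F_z=\beta F-A|\Xi-z|^2,\qquad V(z)=\max_{\mathcal K}(F_z-I).$$

**Lemma 4.2.** *Fix $X$, $B$ and a bound on $\|f\|_{C^2}$. There are $\beta_0,M,A_0>0$, depending only on these, and $\gamma=\gamma(\kappa)>0$ with the following property. Suppose that $F_z-I$ has a maximizer whose function $\psi$ in (2.4) is $B$-regular.*

*(a) If $A=0$, $\beta\le\beta_0$ and $|\psi|\le B\beta$, then*

$$\mathbf Ee^{N\beta F(\pi^N)}=(1+O(\beta N^{-\gamma}))\,\mathbf Ee^{N\beta F(m^N)}.$$

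*(b) If $A\ge A_0$ is fixed, then, uniformly in $\beta$ and in bounded $z$,*

$$\mathbf Ee^{NF_z(\pi^N)}=(1+O(N^{-\gamma}))\,\mathbf Ee^{NF_z(m^N)}\asymp e^{NV(z)}.$$

**Proof.** Let $x_0=X(\rho^\psi)$ and

$$f_N(y)=N\big(f(x_0+y/\sqrt N)-f(x_0)\big)-\sqrt N\,\nabla f(x_0)\cdot y.$$

Then $|f_N(y)|\lesssim|y|^2$ and $|\nabla f_N(y)|\lesssim|y|$. By (2.4), the linear term in (3.1) cancels that of $NF_z$. Hence, for both models,

$$\mathbf Ee^{NF_z(\mu^N)}=e^{NV(z)}\,\mathbf E^\psi e^Z,\qquad Z=R+\beta f_N(X(Y))-A|\Xi(Y)|^2+O((\beta+A)/N). \tag{4.2}$$

Put $\hat Z=Z/\beta$ in case (a) and $\hat Z=Z$ in case (b).

*Integrability in case (a).* Proposition 3.1(i) and (ii), with $\epsilon$ of order one, give $[\hat Z]_1\lesssim1$. Outside $\Omega_N$, (3.6) gives $|\hat Z|\lesssim\mathcal N$. By Lemma 3.5 and Cauchy–Schwarz, $\mathbf E^\psi e^{c_1|\hat Z|}\lesssim1$ for some $c_1>0$. We set $\beta_0=\min(1,c_1/4)$.

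*Integrability in case (b).* By Proposition 3.1(ii),

$$2|R|\le2B|R_1|+C\epsilon^{-2}\|(1-\Pi_M)Y\|_*^2+C\epsilon^{-2}|\Xi(Y)|^2 .$$

Choose $\epsilon$ small, and then $M$ large, so that the sum of the first two terms has $[\cdot]_1$-norm at most one. For large $A_0$, the penalty absorbs the last term and $f_N$.

Outside $\Omega_N$, (3.6) gives in the same way $2Z\le C(M^{-2}+K^{-1})(\mathcal N+\mathcal N_M)$. For large $M$, Hölder's inequality bounds the contribution of this event by $e^{CK^3-cK^4}$. Thus $\mathbf E^\psi e^{2Z}\lesssim1$.

*Comparison of laws.* Now take $\epsilon\approx N^{-\alpha}$ and $M'\approx N^{6\alpha}$, with $\alpha>0$ small. By Proposition 3.1(i) and (ii),

$$\mathbf E^\psi\big[1_{\Omega_N}|R-\mathcal Q_\epsilon(w,\Pi_{M'}Y)|\big]\lesssim|\psi|\big(\sqrt\epsilon+K^{-1}+\epsilon^{-2}M'^{-1/2}\big)\lesssim|\psi|N^{-\alpha/2}.$$

So, up to an error $O(N^{-\alpha/2})$ in $L^1(\Omega_N)$, we have $\hat Z=\Theta(\xi)$. Here $\xi$ consists of $X(Y)$ and the coordinates of $\Pi_{M'}Y$, and *$\Theta$ is the same function for both models*.

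The dimension of $\xi$ and the $C^{k_0}$ norms of its test functions are $N^{O(\alpha)}$. We have $|\nabla\Theta(\xi)|\lesssim N^{O(\alpha)}|\xi|$, and $|\xi|\le N^{O(\alpha)}$ outside an event of probability $O(N^{-\alpha})$. The constants in these exponents depend only on $k_0$.

On that ball, a bounded Lipschitz function of $\Theta$ agrees with a bounded, globally $N^{O(\alpha)}$-Lipschitz function of $\xi$. By Proposition 3.1(iii), the two laws of $\hat Z$ are therefore at $d_{BL}$-distance

$$O\big(N^{-\alpha/2}+N^{O(\alpha)}K^{-1/3}\big).$$

For small $\alpha=\alpha(\kappa)$ this is $O(N^{-2\gamma})$, with $\gamma=\alpha/4$.

*Conclusion.* In case (b), truncate $e^Z$ at $Z=L$. The two values of $\mathbf E^\psi e^Z$ then differ by $O(e^LN^{-2\gamma}+e^{-L})$.

In case (a), the function $(e^{\beta y}-1)/\beta$ and its derivative are $O(e^{c_1|y|/2})$. Truncating at $|\hat Z|=L$ gives a difference $O\big(\beta(e^{c_1L/2}N^{-2\gamma}+e^{-c_1L/2})\big)$.

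Optimize in $L$. Since $Z$ is bounded in probability, $\mathbf E^\psi e^Z\asymp1$, and both claims follow from (4.2). □

### 4.3 Proof of Main Theorem

**Theorem 4.3.** *Let $\pi^N$ be the empirical measure of the process (1.1)–(1.2), started from the product measure with profile $\bar\rho$. Let $m^N$ solve (1.3) with (1.7) and (1.8), where $K=N^\kappa$ and $0<\kappa\le1/20$. There is $\gamma=\gamma(\kappa)>0$ such that, for every observable $F=f\circ X$,*

$$\big|\log\mathbf Ee^{\lambda F(\pi^N)}-\log\mathbf Ee^{\lambda F(m^N)}\big|\le C|\lambda|N^{-1-\gamma}\qquad\text{for all }N\ge N_0,\ |\lambda|\le N.$$

*The constants $C$ and $N_0$ depend on $f$ only through a bound on $\|f\|_{C^2}$.*

**Proof.** Changing the sign of $f$ if necessary, write $\lambda=\beta N$ with $\beta\in(0,1]$. Let $k'$ correspond to $k=k_0$ in Proposition 2.2, and put

$$L=1+\sup_x\|\nabla f(x)\cdot X\|_{C^{k'}}.$$

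By that proposition we can fix $B$ with two properties. First, $\psi$ is $B$-regular whenever $\|X_{\phi,G}\|_{C^{k'}}\le L$. Second, $|\psi|\le B\beta$ for the maximizers of $\beta F-I$.

For $\beta\le\beta_0$, the theorem is Lemma 4.2(a).

Let $\beta\ge\beta_0$, and fix $M$ and $A\ge A_0$ as in Lemma 4.2(b). We decompose

$$\mathbf Ee^{N\beta F(\mu^N)}=(AN/\pi)^{d/2}\int_{\mathbb R^d}\mathbf Ee^{NF_z(\mu^N)}\,dz. \tag{4.3}$$

Put $V^*=\max(\beta F-I)$ and $\mathcal Z=\{z:V(z)\ge V^*-\delta\}$. If $z\in\mathcal Z$ and $\rho$ maximizes $F_z-I$, then $A|\Xi(\rho)-z|^2\le\delta$. In particular $\mathcal Z$ is bounded. The data in (2.4) are

$$\beta\nabla f(X(\rho))\cdot X-2A(\Xi(\rho)-z)\cdot\Xi .$$

Choose $\delta>0$, depending on $A$ and $M$, so small that the second term has $C^{k'}$ norm at most one. Then $\psi$ is $B$-regular, with the $B$ that was fixed *before* $A$ and $M$. So Lemma 4.2(b) applies uniformly on $\mathcal Z$. The contributions of $\mathcal Z$ to (4.3) for the two models thus have ratio $1+O(N^{-\gamma})$.

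Let $\rho^*$ maximize $\beta F-I$. Then $V(z)\ge V^*-A|z-\Xi(\rho^*)|^2$, so both contributions are at least $ce^{NV^*}$.

On a bounded part of $\mathcal Z^c$, Lemma 4.1 bounds the contribution by $e^{N(V^*-\delta/2)}$, uniformly in $\beta$. The same bound holds for large $|z|$, where $F_z\le\|f\|_\infty-A(|z|-C)^2$. The two Laplace transforms therefore have ratio $1+O(N^{-\gamma})$. As $\beta\ge\beta_0$, this is the claim. □

### 4.4 Consequences and Limitations

The theorem compares probabilities of arbitrary events, once the observation is blurred by an arbitrarily small fraction of its typical fluctuation.

**Corollary 4.4.** *Let $X$ be an $\mathbb R^n$-valued linear statistic, $h>0$, and $\xi$ an independent standard Gaussian vector. Uniformly over all Borel subsets $D$ of a fixed ball,*

$$\mathbf P\big(X(\pi^N)+hN^{-1/2}\xi\in D\big)=(1+O(N^{-\gamma}))\,\mathbf P\big(X(m^N)+hN^{-1/2}\xi\in D\big).$$

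**Proof.** Up to a common factor, the two densities at $x$ are $\mathbf Ee^{NF(\mu^N)}$ with $F=-|X-x|^2/(2h^2)$. □

**Theorem 4.5.** *Suppose that $F-I$ has a maximizer $\rho^*$, with value $V^*$, such that for some $c>0$*

$$(F-I)(\rho)\le V^*-c\big(\|\rho-\rho^*\|_*^2+\|\rho_T-\rho^*_T\|_{H^{-1}}^2\big),\qquad\rho\in\mathcal K.$$

*Define $\psi$ by (2.4), and $w,\mathcal Y$ as in Section 3.1. Then $\mathcal Q=\lim_{\epsilon\to0}\mathcal Q_\epsilon(w,\mathcal Y)$ exists in $L^1$, and*

$$\lim_{N\to\infty}e^{-NV^*}\mathbf Ee^{NF(\pi^N)}=\mathbf E\exp\Big(\mathcal Q+\tfrac12X(\mathcal Y)\cdot\nabla^2f(X(\rho^*))X(\mathcal Y)\Big)\in(0,\infty).$$

*In particular, the prefactor depends on the microscopic rates only through $\Phi$ and $\sigma$.*

**Proof.** By Proposition 3.1(i) and (iii), $(Y,X(Y))$ converges in law to $(\mathcal Y,X(\mathcal Y))$, with the norm $\|\cdot\|_*$ in the first component. Part (ii) and Fatou's lemma give

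$$\mathbf E|\mathcal Q_\epsilon(w,\mathcal Y)-\mathcal Q_{\epsilon'}(w,\mathcal Y)|\lesssim\sqrt\epsilon+\sqrt{\epsilon'}.$$

So $\mathcal Q$ exists, and $R$ converges to it in law, jointly with $(Y,X(Y))$.

In (4.3) take $\beta=1$, $A=2A_0$ and $z=\Xi(\rho^*)+y/\sqrt N$. Tilting by the fixed function $\psi$ gives

$$e^{-NV^*}\mathbf Ee^{NF_z(\pi^N)}=\mathbf E^\psi\exp\big(R+f_N(X(Y))-A|\Xi(Y)-y|^2+o(1)\big).$$

Since $A|\Xi-y|^2\ge A_0|\Xi|^2-A|y|^2$, the proof of Lemma 4.2(b) shows that the integrand is bounded in $L^2$. For each $y$, the expectation therefore converges to its Gaussian counterpart.

The growth assumption gives $V(z)\le V^*-c'|y|^2/N$. By Lemma 4.2(b), the left side is $O(e^{-c'|y|^2})$ on $\mathcal Z$, while $\mathcal Z^c$ is negligible. Dominated convergence in $y$ and Fubini's theorem finish the proof. □

**Proposition 4.6.** *Let $\tilde m^N$ solve (1.3) without counterterms, that is, with $K_2$ and $K_4$ replaced by $0$ in (1.7). Let $X$ be a linear statistic, and let $\varphi$ be as in (M3) for $\psi=0$. Then*

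$$\mathbf EX(\tilde m^N)-\mathbf EX(\pi^N)=\frac{K_2}{2N}\int_0^T\!\!\int_{\mathbb T}\chi(\rho^0)\big(\Phi''(\rho^0)\partial^2\varphi+2\sigma''(\rho^0)E\,\partial\varphi\big)+O(N^{-1-\gamma}),$$

*whereas $\mathbf EX(\pi^N)=X(\rho^0)+O(N^{-1})$.*

**Proof.** The values of the counterterms were used only in (3.10). Elsewhere we used only that they are $O(K/N)$. So Section 3 holds for $\tilde m^N$, with $R$ replaced by

$$R-\iint\chi\,\big(K_2(w-b^2)+K_4b^2\big).$$

By the proof of Lemma 4.2(a), the two logarithmic Laplace transforms of $N\beta X$ differ by this integral plus $O(\beta N^{-\gamma})$. Divide by $N\beta$ and let $\beta\to0$. Then $\rho^\psi\to\rho^0$ and $\psi/\beta\to\varphi$ by Proposition 2.2, which gives the first claim. The same limit in (4.2) gives the second. □

**Remark 4.7.** *Gaussian models.* Take simple exclusion with $E=0$ and constant $\bar\rho\ne1/2$. Let $F(\mu)=\langle\mu_T,\phi\rangle$ with $\int\phi^3\ne0$. By stationarity,

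$$\log\mathbf Ee^{\lambda F(\pi^N)}=\sum_x\log\big(1-\bar\rho+\bar\rho e^{\lambda\phi(x/N)/N}\big).$$

Its third difference in $\lambda$ at the origin, with step $\sqrt N$, is of exact order $N^{-1/2}$. For a Gaussian field this difference vanishes. So no sequence of Gaussian fields satisfies (1.4), even for $|\lambda|\le3\sqrt N$.

*Higher dimensions.* On $(\mathbb Z/n\mathbb Z)^d$, with $N=n^d$ sites, consider two symmetric exclusion processes with exchanges along the axes. The first has rate $n^2$ at distance one. The second has rates $n^2/2$ and $n^2/8$ at distances one and two. Both have $\Phi(r)=r$ and $\sigma=\chi$. The mean of the first Fourier mode decays at rate

$$4\pi^2-\tfrac{(2\pi)^4}{12}\,a\,n^{-2}+O(n^{-4}),$$

with $a=1$ and $a=5/2$ respectively. If this mode is present initially, the two means differ by order $N^{-2/d}$. For $d\ge2$, no common model can therefore approximate both with weak error $o(1/N)$.

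## A Analytic Setup

### A.1 A Gradient Estimate

**Lemma A.1.** *Let $a_1,a_2$ be measurable with $c\le a_1\le C$ and $|a_2|\le C$, and let $\phi,G$ be smooth. Then*

$$\partial_t\psi+a_1\partial^2\psi+a_2q_\psi=-G,\qquad\psi_T=\phi$$

*has a unique solution in $\mathcal W$. Its norm in $\mathcal W$ is bounded in terms of $c$, $C$, $\|\phi\|_{C^1}$ and $\|G\|_\infty$.*

**Proof.** First let the coefficients be smooth, and multiply $q_\psi$ by a smooth cutoff in $\partial\psi$. A classical solution exists, and $|\psi|\le M_0:=\|\phi\|_\infty+T\|G\|_\infty$.

Following [Kru67], put

$$\omega(z)=\alpha^{-1}\log(1+\alpha Lz),\qquad L=e^{\alpha(2M_0+1)}(1+\|\partial\phi\|_\infty),$$

and define $z_0$ by $\omega(z_0)=2M_0+1$. On $[0,z_0]$ we have $\omega'\ge1+\|\partial\phi\|_\infty$ and $\omega''=-\alpha\omega'^2$. Extend $\psi$ periodically and consider

$$\Psi=\pm(\psi(t,u)-\psi(t,u'))-\omega(u-u'),\qquad0\le u-u'\le z_0.$$

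A positive maximum of $\Psi$ must have $t<T$ and $0<u-u'<z_0$. At such a point $\partial_t\Psi\le0$, and $\pm\partial\psi=\omega'$ at both $u$ and $u'$. Moreover $\pm\partial^2\psi(u)\le\omega''$ and $\mp\partial^2\psi(u')\le\omega''$. The equation then gives $\partial_t\Psi\ge(2c\alpha-C')\omega'^2$, with $C'$ independent of $\alpha$ and of the cutoff. For large $\alpha$ this is a contradiction.

Hence $|\partial\psi|\le L$, and the cutoff can be removed. Multiplying the equation by $\partial^2\psi$ bounds $\partial^2\psi$ in $L^2$, and then also $\partial_t\psi$.

Measurable coefficients are treated by approximation: along a subsequence, $\psi$ converges uniformly, $\partial\psi$ strongly in $L^2$ and $\partial^2\psi$ weakly.

The difference $\delta$ of two solutions satisfies $|\partial_t\delta+a_1\partial^2\delta|\lesssim|\partial\delta|$. Multiplying by $\partial^2\delta$ and using Grönwall's lemma gives $\partial\delta=0$, and then $\delta=0$. □

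### A.2 Concentration Inequalities

**Lemma A.2.** *Under a product measure on $\{0,1\}^{\mathbb Z/N\mathbb Z}$, the following hold.*

*(a) Let $j\in\{1,2\}$, and let $(Z_x)_{x\in D}$ be centred with $\|Z_x\|_{(j)}\le a$. If each $Z_x$ depends only on sites within distance $l\ge1$ of $x$, then $\|\sum_xZ_x\|_{(j)}\lesssim a\sqrt{l|D|}$.*

*(b) If $Z=\sum_{x,y}Q_{xy}\bar\eta_x\bar\eta_y$, then*

$$\mathbf P(|Z-\mathbf EZ|>t)\le2\exp\big(-c\min(t^2/\|Q\|_{HS}^2,\ t/\|Q\|_{op})\big).$$

*In particular $\|Z-\mathbf EZ\|_{(1)}\lesssim\|Q\|_{HS}$.*

**Proof.** For (a), split $D$ into $O(l)$ classes $D_i$ of independent variables. The inequalities of Hoeffding and Bernstein bound the norm of the sum over $D_i$ by $Ca\sqrt{|D_i|}$. Conclude with Cauchy–Schwarz. Part (b) is the Hanson–Wright inequality [Ver18, Theorem 6.2.1]. □

### A.3 Commutator Estimates

Let $\Gamma$ be the Fourier multiplier $\epsilon^{-1}+|n|$. An operator $\mathcal T$ has *order $j$* if, for each $a$, the operator $\Gamma^a\mathcal T\Gamma^{-a-j}$ is bounded on $L^2$, uniformly in $\epsilon$ and $K$. A *symbol of order $j$* is a function with $|p^{(i)}(\xi)|\lesssim(\epsilon^{-1}+|\xi|)^{j-i}$ for $i=0,1,2$. For example, $\theta^2$ has order $0$ if $\epsilon^{-1}\le K$, and $\partial$ has order $1$.

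We write $\mathcal T\simeq\mathcal T'$ if $|\langle Y,(\mathcal T-\mathcal T')Y\rangle|\lesssim\|\Gamma^{-1}Y\|^2$ for all real $Y$.

**Lemma A.3.** *(a) Let $\mathcal T$ be a product of smooth real functions, even real symbols and exactly one factor $\partial$, whose orders add up to $-1$. Then $\mathcal T\simeq0$.*

*(b) If $p$ is an even real symbol of order $0$ and $\alpha_1,\alpha_2$ are smooth and real, then $\alpha_1p\,\alpha_2\simeq\alpha_1\alpha_2\,p$.*

*The constants involve only finitely many derivatives of the functions.*

**Proof.** The weights $\epsilon^{-1}+|n|$ at $n$ and $n+l$ have ratio at most $1+|l|$. Hence multiplication by a smooth function has order $0$.

Let $p$ be a symbol of order $j$. The commutator $[\alpha,p]$ has Fourier matrix $\hat\alpha(n-n')(p(n')-p(n))$. The double commutator $[\alpha_1,[\alpha_2,p]]$ involves second differences of $p$ in the same way. By the mean value theorem and Young's inequality, they have orders $j-1$ and $j-2$.

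In (a), the adjoint $\mathcal T^*$ is minus the product in reverse order. Reordering creates only commutators, so $\mathcal T+\mathcal T^*$ has order $-2$.

In (b), the difference is $\alpha_1[p,\alpha_2]$. Its symmetric part is $\frac12[\alpha_1,[p,\alpha_2]]$, which has order $-2$. □

## References

[ADLW08] C. Appert-Rolland, B. Derrida, V. Lecomte, F. van Wijland. Universal cumulants of the current in diffusive systems on a ring. *Phys. Rev. E* 78, 2008.

[BB90] G. Ben Arous, M. Brunaud. Méthode de Laplace: étude variationnelle des fluctuations de diffusions de type "champ moyen". *Stochastics* 31, 1990.

[BFG13] L. Bertini, A. Faggionato, D. Gabrielli. Large deviation principles for nongradient weakly asymmetric stochastic lattice gases. arXiv:1011.1082.

[CF23] F. Cornalba, J. Fischer. The Dean–Kawasaki equation and the structure of density fluctuations in systems of diffusing particles. *Arch. Ration. Mech. Anal.* 247, 2023.

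[CFIR26] F. Cornalba, J. Fischer, J. Ingmanns, C. Raithel. Density fluctuations in weakly interacting particle systems via the Dean–Kawasaki equation. arXiv:2303.00429.

[DDP26] A. Damnjanović, A. Djurdjevac, N. Perkowski. On the role of positivity preservation for high order approximations of the Dean–Kawasaki equation. arXiv:2608.00838.

[DFBG11] A. Donev, A. de la Fuente, J. B. Bell, A. L. Garcia. Enhancement of diffusive transport by nonequilibrium thermal fluctuations. arXiv:1103.5244.

[DFG20] N. Dirr, B. Fehrman, B. Gess. Conservative stochastic PDE and fluctuations of the symmetric simple exclusion process. arXiv:2012.02126.

[DJP25] A. Djurdjevac, X. Ji, N. Perkowski. Weak error of Dean–Kawasaki equation with smooth mean-field interactions. arXiv:2502.20929.

[DKP24] A. Djurdjevac, H. Kremp, N. Perkowski. Weak error analysis for a nonlinear SPDE approximation of the Dean–Kawasaki equation. arXiv:2212.11714.

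[FG23] B. Fehrman, B. Gess. Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift. *Invent. Math.* 234, 2023.

[FK22] P. Friz, T. Klose. Precise Laplace asymptotics for singular stochastic PDEs: the case of 2D gPAM. *J. Funct. Anal.* 283, 2022.

[GJ14] P. Gonçalves, M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. arXiv:1309.5120.

[GJS17] P. Gonçalves, M. Jara, M. Simon. Second order Boltzmann–Gibbs principle for polynomial functions and applications. arXiv:1507.06076.

[GK26] B. Gess, V. Konarovskyi. Higher-order Gaussian approximations on path space for the simple symmetric exclusion process. arXiv:2610.13308.

[GLP99] G. Giacomin, J. L. Lebowitz, E. Presutti. Deterministic and stochastic hydrodynamic equations arising from simple microscopic model systems. In *Stochastic Partial Differential Equations: Six Perspectives*, AMS, 1999.

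[GuJ13] M. Gubinelli, M. Jara. Regularization by noise and stochastic Burgers equations. *Stoch. PDE Anal. Comput.* 1, 2013.

[GWZ26] B. Gess, Z. Wu, R. Zhang. Higher order fluctuation expansions for nonlinear stochastic heat equations in singular limits. 2026.

[JM18] M. Jara, O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.

[KOV89] C. Kipnis, S. Olla, S. R. S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. *Comm. Pure Appl. Math.* 42, 1989.

[Kro96] V. F. Krotov. *Global Methods in Optimal Control Theory*. Dekker, 1996.

[Kru67] S. N. Kruzhkov. Nonlinear parabolic equations in two independent variables. *Trans. Moscow Math. Soc.* 16, 1967.

[Kry13] N. V. Krylov. A relatively short proof of Itô's formula for SPDEs and its applications. *Stoch. PDE Anal. Comput.* 1, 2013.

[Lie96] G. M. Lieberman. *Second Order Parabolic Differential Equations*. World Scientific, 1996.

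[LR15] W. Liu, M. Röckner. *Stochastic Partial Differential Equations: An Introduction*. Springer, 2015.

[LS26] C. Landim, S. Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.

[LSU68] O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva. *Linear and Quasilinear Equations of Parabolic Type*. AMS, 1968.

[Spo91] H. Spohn. *Large Scale Dynamics of Interacting Particles*. Springer, 1991.

[Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

[Yau91] H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg–Landau models. *Lett. Math. Phys.* 22, 1991.
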